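\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\Q}{\mathfrak Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator*{\colim}{colim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
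\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Tensor triangular geometry of mod $p$ cochains]{Tensor triangular geometry of mod $p$ cochains on an arbitrary space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Balmer spectrum of perfect modules over the mod $p$ cochains on any connected space is the homogeneous spectrum of its cohomology ring, with no finiteness hypothesis. When the cohomology is Noetherian we also classify the localizing subcategories, settling the stratification problem of Barthel, Castellana, Heard, and Valenzuela.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The thick subcategory theorem of Hopkins and Smith \cite{hs} has several algebraic relatives in which the answer is read off from a ring. For perfect complexes over a commutative ring, this was shown by Hopkins and Neeman in the Noetherian case \cite{neeman} and by Thomason in general \cite{thomason}. For a finite group $G$, Benson, Carlson, and Rickard \cite{bcr} classified thick tensor ideals by means of $H^*(G;\FF_p)$, and Benson, Iyengar, and Krause \cite{bik-groups} did the same for localizing ideals.

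When $G$ is a $p$-group, the last two results concern modules over the cochain algebra $C^*(BG;\FF_p)$. One may therefore ask which spaces can take the place of $BG$. Positive answers were obtained for classifying spaces of compact Lie groups and their homotopical analogues in \cite{bg,bchv-groups}, and for certain complete intersection spaces in \cite{shamir}. Barthel, Castellana, Heard, and Valenzuela \cite{bchv} took up the problem for all spaces with Noetherian cohomology. They solved it for several further classes, including $H$-spaces, and reduced the general case to an analogue of Chouinard's theorem, which they left open. Beyond the Noetherian setting, Gallauer treated thick ideals for profinite groups \cite[Proposition 6.5]{gal-tate}.

Litterell's work on the mod 2 Steenrod algebra \cite{litterell} shows both how to approach a non-Noetherian problem of this kind and what can go wrong. He combines continuity of the Balmer spectrum with a nilpotence theorem for a cover, and uses the fact that supports on the cover are invariant under an infinite-dimensional Hopf algebra. The resulting spectrum is a space of orbits, and it is strictly larger than the spectrum of the cohomology ring. We apply this method at each stage of a Postnikov tower. The new point is that, for spaces, cohomology separates the orbits.

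Let $\D(X)$ denote the category of local systems on $X$ of complexes of $\FF_p$-vector spaces with finite-dimensional total cohomology.

\begin{thm}\label{thm:main}
For every connected space $X$, the natural maps
\[\Spc(\D(X))\to\Spc(\Perf(C^*(X;\FF_p)))\to\Spec^h(H^*(X;\FF_p))\]
are homeomorphisms. Thus the thick tensor ideals of $\D(X)$, and the thick subcategories of $\Perf(C^*(X;\FF_p))$, correspond bijectively to the Thomason subsets of $\Spec^h(H^*(X;\FF_p))$.
\end{thm}

This covers, for example, connected loop spaces and classifying spaces of arbitrary discrete or topological groups. The rational analogue is false (Remark \ref{rem:rational}), although Mathew proved it for perfect modules under a Noetherian hypothesis \cite{mathew}. Our second result settles the problem of \cite{bchv}.

\begin{thm}\label{thm:strat}
Let $X$ be a connected space for which $H^*(X;\FF_p)$ is Noetherian. Then cohomological support is a bijection from the localizing subcategories of $\Mod(C^*(X;\FF_p))$ to the subsets of $\Spec^h(H^*(X;\FF_p))$.
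\end{thm}

Section 2 collects background and sets up supports for algebras. Section 3 recalls the case of elementary abelian groups and adds bounds that do not depend on the rank. Section 4 proves a nilpotence theorem for Eilenberg--Mac Lane spaces. Section 5 computes the spectrum for finite Postnikov towers of $p$-groups, and Section 6 deduces Theorem \ref{thm:main} by continuity. Section 7 proves Theorem \ref{thm:strat} using algebraic Smith theory. The appendix contains the algebra that separates the orbits, namely a lying-over theorem for arbitrary inclusions of unstable algebras.

\subsection{Conventions}

Cochains and cohomology have coefficients in $\FF_p$. The letter $E$ denotes an elementary abelian $p$-group, and $H^*E=H^*BE$. Elements, ideals, localizations, and residue fields of graded rings are homogeneous unless we say otherwise. For odd $p$, elements of odd degree lie in every prime. We write $V_X=\Spec^h(H^*X)$, and $f_*:V_{X'}\to V_X$ for the map induced by $f:X'\to X$.

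\section{Preliminaries}

\subsection{Tensor triangular geometry}

Let $\mathcal C$ be an essentially small rigid tt-category. Its thick tensor ideals correspond to the Thomason subsets of $\Spc(\mathcal C)$ \cite{balmer-spec}. In particular, $M$ lies in the ideal $\langle N\rangle$ generated by $N$ exactly when $\supp(M)\subseteq\supp(N)$. The comparison map $\rho:\Spc(\mathcal C)\to\Spec^h(\End^*(\one))$ of \cite{balmer-sss} is natural and satisfies $\rho^{-1}(V(a))=\supp(\cone(a))$. It is continuous for the constructible topologies, which are compact Hausdorff.

A faithful tt-functor induces a surjection on spectra \cite[Theorem 1.3]{balmer-surj}. We also use continuity \cite[Section 8]{gal-filtered}: if a filtered system $\mathcal C_\alpha\to\mathcal C$ reaches every morphism up to isomorphism and consists of conservative functors, then $\Spc(\mathcal C)\cong\lim\Spc(\mathcal C_\alpha)$.

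\subsection{Cochains and supports}

A space is \emph{$p$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all finite $p$-groups. For such a space $\D(X)$ is generated by its unit, so $\D(X)\simeq\Perf(C^*X)$. A map of connected $p$-finite spaces is a finite composite of principal $K(\ZZ/p,n)$-fibrations with $n\geq0$. Cochains carry pullbacks of $p$-finite spaces to relative tensor products \cite{dwyer}.

Let $R$ be an $E_\infty$-algebra over $\FF_p$, with cohomology ring $H$. For a finite sequence $a$ in $H$, write $M/a=M\otimes_R\bigotimes_i\cone(a_i)$. The element $a_i^2$ acts as zero on $\cone(a_i)$, so every element of the ideal $(a)$ acts nilpotently on $M/a$. Conversely, if $M\neq0$ and each $a_i$ acts nilpotently on $\pi_*M$, then $M/a\neq0$.

\begin{defn}
For an associative $R$-algebra $A$, let $\sigma(A)=\sigma_R(A)$ be the set of $\p\in\Spec^h(H)$ such that $(A/a)[s^{-1}]\neq0$ for every finite sequence $a$ in $\p$ and every $s\notin\p$.
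\end{defn}

A localization of $A/a$ vanishes exactly when the same localization of the algebra $A\langle a\rangle=A\otimes_R\End_R(R/a)$ does. Hence the condition is equivalent to $(A/a)_\p\neq0$ for all $a$ in $\p$.

\begin{lem}\label{lem:push}
Let $g:R\to R'$ be a map of $E_\infty$-algebras and $A'$ an $R'$-algebra. Every $\p\in\sigma_R(A')$ lies under some $\q\in\sigma_{R'}(A')$.
\end{lem}

\begin{proof}
By Zorn's lemma, choose a set $\q\supseteq g(\p)$ of homogeneous elements that is maximal subject to $(A'/b)_\p\neq0$ for all finite $b$ in $\q$. The remarks above show that $\q$ is an ideal, and it misses $g(H\smallsetminus\p)$. If $s\notin\q$, then $s$ acts invertibly on $(A'/b)_\p$ for some finite $b$ in $\q$, and hence for all larger $b$. It follows that $\q$ is prime and lies in $\sigma_{R'}(A')$.
\end{proof}

\begin{lem}\label{lem:kunneth}
For $i=1,2$, let $A_i$ be an $R_i$-algebra and $\p_i\in\sigma(A_i)$. Every prime $\Q$ of $H_1\otimes H_2$ over $\p_1$ and $\p_2$ belongs to $\sigma(A_1\otimes_{\FF_p}A_2)$.
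\end{lem}

\begin{proof}
Fix a finite sequence $b$ in $\Q$ and $s\notin\Q$. After taking $p$-th powers, they lie in $H_1'\otimes H_2'$ for finitely generated, strictly commutative subalgebras $H_i'\subseteq H_i$. Let $\p_i'$ and $\Q'$ be the contracted primes, let $a_i$ generate $\p_i'$, and let $\kappa_i$ be the residue field of $\p_i'$.

The module $M_i=(A_i/a_i)_{\p_i'}$ is nonzero, and a power of $\p_i'$ kills its homotopy. So the homotopy of $N=(M_1\otimes_{\FF_p}M_2)_{\Q'}$ has a finite filtration whose quotients are free, and not all zero, over the regular local ring $(\kappa_1\otimes\kappa_2)_{\Q'}$. Lift a regular system of parameters of this ring to a sequence $t$ in $\Q'$. Then $\pi_*(N/t)=\pi_*(N)/(t)$ is nonzero and killed by a power of $\Q'$. Thus $N/(t,b)\neq0$, which forces $((A_1\otimes A_2)/b)[s^{-1}]\neq0$.
\end{proof}

\subsection{Unstable algebras}

For an unstable module $M$ over the Steenrod algebra, let $M^\ev$ be its even part if $p$ is odd, and all of $M$ if $p=2$. Let $P_0$ be the top Steenrod operation on $M^\ev$. On an unstable algebra it is the $p$-th power. Lannes's functor $T_E$ is left adjoint to $H^*E\otimes-$, and $T_E^0$ is its part in degree zero. We use the following facts from \cite{lannes,schwartz}.

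\begin{enumerate}[(L1)]
\item $T_E$ is exact, commutes with tensor products, and preserves unstable algebras. In particular $H^*E$ is injective. For an unstable algebra $K$, the ring $T_E^0K$ satisfies $x^p=x$, and its characters are the unstable algebra maps $K\to H^*E$.
\item If $M$ has no nonzero map to any $H^*E$, then $P_0$ is locally nilpotent on $M^\ev$.
\item If $X$ is $p$-finite, then $T_EH^*X\cong H^*\Map(BE,X)$. Thus $[BE,X]$ is the set of unstable algebra maps $H^*X\to H^*E$.
\end{enumerate}

\begin{rem}\label{rem:rational}
Some input of this kind is necessary. Consider the rational minimal model $R=\QQ[x,y]\otimes\Lambda(\lambda)$ with $|x|=2$, $|\lambda|=3$, $|y|=4$, and $dy=\lambda x$. Its even cohomology is $\QQ[x]$. The perfect module $R/(x,y)=\Lambda(\lambda)$ is killed by base change to $\QQ[y^{\pm1}]$ but not by base change to $\QQ$. This gives two primes of $\Perf(R)$ over the maximal ideal. The cause is that invariant functions do not separate the orbits of the action $y\mapsto y+tx$.
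\end{rem}

\section{Elementary abelian groups}

For $X=BE$, the map $\rho$ is a homeomorphism \cite{bcr}, \cite[Proposition 8.5]{balmer-sss}. Write $V_E(M)=\rho(\supp(M))$. Choose a basis $g_1,\dots,g_r$ of $E$, and for $v\in\overline\FF_p^{\,r}$ define
\[\alpha_v:\overline\FF_p[t]/(t^p)\to\overline\FF_pE,\qquad t\mapsto\textstyle\sum v_i(g_i-1).\]
By \cite{avrunin-scott}, the variety $V_E(M)$ is the set of $v$ for which $\alpha_v^*M$ is not perfect. The usual Frobenius twist can be ignored, since this set is defined over $\FF_p$. We need two statements that hold uniformly in $r$.

\begin{lem}\label{lem:bound}
Given integers $a_1,\dots,a_c$, there exist $m$ and $d$ with the following property. For every $E$ and every nonzero $M\in\D(BE)$ that has a filtration with layers $\FF_p[a_1],\dots,\FF_p[a_c]$, the set $V_E(M)$ is cut out by $m$ elements of $H^dE$.
\end{lem}

\begin{proof}
For a finite-dimensional augmented algebra $\Lambda$, let $\Omega(\Lambda)$ be the normalized cobar algebra computing $\Ext_\Lambda$ of the ground field. The filtration presents $M$ as a twisted complex over $\Omega(\FF_pE)$. This is a strictly triangular $c\times c$ matrix $\delta$ whose entries have degrees determined by the $a_i$, say at most $n_0$.

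The complex $\alpha_v^*M$ is presented by $\Omega(\alpha_v)(\delta)$. The entries of this matrix lie in finite-dimensional spaces independent of $E$, and their coordinates are polynomials in $v$ of degree at most $(p-1)n_0$.

Fix $n>\max(-a_i)$. Then $\alpha_v^*M$ is not perfect if and only if $\Ext^n(\overline\FF_p,\alpha_v^*M)\neq0$. This is a rank condition on two consecutive differentials of the twisted complex. It is therefore the vanishing of a bounded number of polynomials in $v$ of bounded degree. The set is a nonempty cone, so we may pass to homogeneous components and raise them to a common degree.
\end{proof}

\begin{lem}\label{lem:kollar}
Let $\Pi=\prod_\alpha H^*E_\alpha$, a product of graded rings. Every nonempty constructible subset of $\Spec^h(\Pi)$ contains a prime coming from one of the factors.
\end{lem}

\begin{proof}
Suppose $V(b_1,\dots,b_m)\smallsetminus V(s)$ contains no such prime. After taking $p$-th powers, all components of these elements lie in the polynomial parts of the $H^*E_\alpha$. In each factor, $s$ is in the radical of $(b_1,\dots,b_m)$. Koll\'ar's effective Nullstellensatz \cite{kollar} bounds the required exponent in terms of $m$ and the degrees of the $b_i$, independently of the number of variables. Hence $s^N\in(b_1,\dots,b_m)$ in $\Pi$ for some $N$, and the set is empty.
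\end{proof}

\section{Eilenberg--Mac Lane spaces}

In this section $B=K(\ZZ/p,n+1)$ with $n\geq0$. We show that the base point of $B$ detects nilpotence on the locus where the classes of positive degree vanish. For $n=0$ this is the argument of Quillen and Venkov \cite{qv}. In general we use a vanishing range, in the spirit of \cite{palmieri}.

Local systems on $B$ are dg modules over the chains on $K(\ZZ/p,n)$. By Cartan's constructions \cite{cartan}, this dg algebra is quasi-isomorphic to
\[\Lambda=\bigotimes_{i}\Lambda_i,\qquad\Lambda_i=\FF_p[\gamma_i]/(\gamma_i^{e_i}),\quad e_i\in\{2,p\},\]
with zero differential. The number of generators of degree at most $D$ is $O((\log D)^n)$, and we order them by degree. The external tensor product of modules over the factors is written $\boxtimes$. We assume no compatibility between $\boxtimes$ and the tensor product of local systems.

The ring $\Ext_{\Lambda_i}(\FF_p,\FF_p)$ is finite and free over $\FF_p[y_i]$, where $y_i$ is the periodicity class of Ext-degree 1 or 2. We regard $y_i$ as an element of $H^{>0}B$.

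\begin{prop}\label{prop:nil}
Let $\xi:N\to\one$ be a map in $\D(B)$ that vanishes at the base point. There exist $j$ and $r$ such that $h(\xi^{\otimes r})=0$ for every graded homology theory $h$ on $\D(B)$ in which $y_1^2,\dots,y_j^2$ act as zero on $h(\one)$.
\end{prop}

\begin{proof}
Let the cohomology of the stalk of $N$ lie in degrees at most $c$, where $c\geq1$. By the growth estimate, we can choose $j$ with $4cj^2\leq|\gamma_{j+1}|$. If $n=0$ there is only one factor, and we take $j=1$. Put $r=4j^2$ and
\[C_i=\cone(y_1^{2})\boxtimes\cone(y_2^4)\boxtimes\dots\boxtimes\cone(y_i^{2i})\boxtimes\FF_p,\]
where the last factor is the trivial module over $\Lambda_{>i}=\bigotimes_{l>i}\Lambda_l$. There are maps $\one=C_0\to C_1\to\dots\to C_j$.

First we show that the composite $N^{\otimes r}\to\one\to C_j$ is zero. Form $C_j\to Q$ by including the last factor into the linear dual $\Lambda_{>j}^\vee$. Over $\Lambda_i$, the module $\cone(y_i^{2i})$ is built from at most $4i$ shifts of $\Lambda_i^\vee$. So $Q$ has a filtration with at most $r$ layers, each a finite sum of shifts of $\Lambda^\vee$. Maps into $\Lambda^\vee$ are detected on homology, and $\xi^{\otimes r}$ is a composite of $r$ maps that vanish on homology. Therefore $N^{\otimes r}\to Q$ is zero, and our composite lifts to the fiber $F$ of $C_j\to Q$.

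The map $\Ext_\Lambda(\FF_p,C_j)\to\Ext_\Lambda(\FF_p,Q)$ is the augmentation of $\Ext_{\Lambda_{>j}}(\FF_p,\FF_p)$, tensored with $\bigotimes_{i\leq j}\Ext_{\Lambda_i}(\FF_p,\FF_p)/(y_i^{2i})$. Hence $\Ext_\Lambda(\FF_p,F)$ vanishes in total degrees at most $|\gamma_{j+1}|$, and it vanishes altogether if $n=0$. Since $N^{\otimes r}$ is built from objects $\FF_p[-a]$ with $a\leq cr$, every map $N^{\otimes r}\to F$ is zero.

It remains to see that $h(\one)\to h(C_j)$ is injective. The object $C_i$ is the cone of $v^i$, where $v=\mathrm{id}\boxtimes y_i^2$ is a graded self-map of $C_{i-1}$. This map preserves the Koszul filtration of $C_{i-1}$. That filtration has $i$ layers, each a sum of shifts of $\one$ on which $v$ acts by $y_i^2$. Thus $h(v)^i=0$, and $h(C_{i-1})\to h(C_i)$ is injective.
\end{proof}

\begin{cor}\label{cor:lift}
Let $X$ be connected and $p$-finite, and let $f:X'\to X$ be the fiber of $\chi:X\to B$. Let $A$ be a $C^*X$-algebra. If $\p\in\sigma(A)$ contains $\chi^*H^{>0}B$, then $\p\in f_*\sigma(f^*A)$.
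\end{cor}

\begin{proof}
We have $f^*A=A\otimes_{C^*B}\FF_p$. If the claim fails, Lemma \ref{lem:push} gives $a$ in $\p$ and $s\notin\p$ such that $A_1=A\langle a\rangle[s^{-1}]$ satisfies $A_1\otimes_{C^*B}\FF_p=0$.

The fiber of $C^*B\to\FF_p$ is a filtered colimit of perfect modules. So the unit of $A_1$ lifts along $A_1\otimes\xi$ for some $\xi:N\to\one$ in $\D(B)$ that vanishes at the base point. Multiplying such lifts, we see that it lifts along $A_1\otimes\xi^{\otimes r}$ for every $r$.

Take $j$ and $r$ as in Proposition \ref{prop:nil}, and put $A_2=A_1\langle\chi^*y_1,\dots,\chi^*y_j\rangle$. The proposition applies to $h=\pi_*(A_2\otimes_{C^*B}-)$ and shows that the unit of $A_2$ is zero. This contradicts $\p\in\sigma(A)$.
\end{proof}

\begin{lem}\label{lem:em-full}
For $Y=K(\ZZ/p,n)$ we have $\sigma(C^*Y)=V_Y$.
\end{lem}

\begin{proof}
This is clear for $n=0$. Otherwise $H^*Y$ is free graded-commutative. Given $a$ in $\p$ and $s\notin\p$, their $p$-th powers lie in a polynomial subalgebra $P$ on finitely many generators, over which $H^*Y$ is free. Let $t$ be a regular system of parameters of $P$ at $\p'=\p\cap P$. Then $(C^*Y)_{\p'}/t$ has nonzero homotopy killed by $\p'$. Hence $(C^*Y/a)[s^{-1}]\neq0$.
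\end{proof}

\section{\texorpdfstring{$p$}{p}-finite spaces}

Let $X'\to X$ be a principal fibration with fiber $Y=K(\ZZ/p,n)$. Then $X'\times_XX'\simeq X'\times Y$, and we obtain a split Hopf algebroid $(H^*X',H^*X'\otimes H^*Y)$. It plays the role of the Hopf algebroid in \cite[Section 6]{litterell}. Our first lemma says that its orbits are exactly the fibers of $V_{X'}\to V_X$. We state it in a form that also serves in Section 6.

\begin{lem}\label{lem:orbits}
Let $f:X'\to X$ be a map with $X'$ $p$-finite. Assume that, for every $E$, two maps $BE\to X'$ that agree on $H^*X$ become homotopic in $X$. If $\q_1,\q_2\in V_{X'}$ have the same image in $V_X$, then they are the two projections of a point of $V_{X'\times_XX'}$.
\end{lem}

The assumption holds when $X$ is $p$-finite, by (L3).

\begin{proof}
The unstable algebra $K=H^*X'\otimes_{H^*X}H^*X'$ has a prime lying over both $\q_1$ and $\q_2$. By (L3) and the assumption, every unstable algebra map $K\to H^*E$ factors through $H^*(X'\times_XX')$. Lemma \ref{lem:embed} then shows that the kernel of $K\to H^*(X'\times_XX')$ consists of nilpotent elements. So the prime lifts, by Theorem \ref{thm:cover}.
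\end{proof}

\begin{prop}\label{prop:pullback}
Let $f:X'\to X$ be a map of connected $p$-finite spaces and $A$ a $C^*X$-algebra. Then $\sigma(f^*A)=f_*^{-1}\sigma(A)$.
\end{prop}

\begin{proof}
The inclusion $\subseteq$ holds for any map, directly from the definition. For the other inclusion we may assume that $f$ is principal with fiber $Y=K(\ZZ/p,n)$.

Let $\q_2\in V_{X'}$ lie over $\p\in\sigma(A)$. The classifying map of $f$ is null on $X'$, so Corollary \ref{cor:lift} provides $\q_1\in\sigma(f^*A)$ over $\p$. By Lemma \ref{lem:orbits}, there is $\Q\in V_{X'\times_XX'}$ with projections $\q_1$ and $\q_2$. Under $X'\times_XX'\simeq X'\times Y$ we have
\[\mathrm{pr}_2^*f^*A\simeq\mathrm{pr}_1^*f^*A\simeq f^*A\otimes_{\FF_p}C^*Y.\]
Lemmas \ref{lem:kunneth} and \ref{lem:em-full} put $\Q$ in the support of this algebra. The inclusion $\subseteq$ for $\mathrm{pr}_2$ now gives $\q_2\in\sigma(f^*A)$.
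\end{proof}

\begin{cor}\label{cor:bijective}
If $X$ is connected and $p$-finite, then $\rho:\Spc(\D(X))\to V_X$ is bijective.
\end{cor}

\begin{proof}
Write $R=C^*X$ and fix $\p\in V_X$. Proposition \ref{prop:pullback} for $X\to *$ gives $\p\in\sigma(R)$. So the constructible sets $\supp(R/a)\smallsetminus\supp(R/s)$, for $a$ in $\p$ and $s\notin\p$, are nonempty. They are closed under finite intersections. By compactness their intersection, which is $\rho^{-1}(\p)$, is nonempty.

Lemma \ref{lem:kunneth}, together with Proposition \ref{prop:pullback} for the diagonal $X\to X\times X$, gives
\[\sigma(A_1)\cap\sigma(A_2)\subseteq\sigma(A_1\otimes_RA_2).\]
Suppose that $\mathcal P_1$ and $\mathcal P_2$ lie over $\p$ and that $M\in\mathcal P_1\smallsetminus\mathcal P_2$. Let $A_1$ be the finite localization of $R$ that kills $M$, and let $A_2=\End_R(M)$. Take $a$ in $\p$ and $s\notin\p$.

If $(A_1/a)[s^{-1}]=0$, then $R/a\in\langle M,R/s\rangle\subseteq\mathcal P_1$. If $(A_2/a)[s^{-1}]=0$, then $M/a\in\langle R/s\rangle\subseteq\mathcal P_2$. Both conclusions are false, so $\p\in\sigma(A_1)\cap\sigma(A_2)$. But $A_1\otimes_RA_2=0$, a contradiction.
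\end{proof}

To identify the topology we test on all elementary abelian groups at once.

\begin{thm}\label{thm:pfinite}
If $X$ is $p$-finite, then $\rho:\Spc(\D(X))\to V_X$ is a homeomorphism.
\end{thm}

\begin{proof}
We may assume that $X$ is connected. By Corollary \ref{cor:bijective}, $\rho$ is a homeomorphism for the constructible topologies. It suffices to show that the constructible set $Z=\rho(\supp(M))$ is closed for each nonzero $M$.

Let $\Pi=\prod H^*E$, with one factor for each rank and each class $f\in[BE,X]$. The preimage of $Z$ in the factor indexed by $f$ is $V_E(f^*M)$. A finite filtration of $M$ by shifts of $\one$ pulls back along every $f$. Lemma \ref{lem:bound} therefore gives $b_1,\dots,b_m\in\Pi^d$ that cut out all the sets $V_E(f^*M)$ simultaneously.

The preimage of $Z$ in $\Spec^h(\Pi)$ and the set $V(b_1,\dots,b_m)$ are constructible and agree on every factor. By Lemma \ref{lem:kollar} they are equal. The kernel of $H^*X\to\Pi$ consists of nilpotent elements, by (L3) and Lemma \ref{lem:embed}. Hence $Z$ is closed by Theorem \ref{thm:cover}.
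\end{proof}

\section{Arbitrary spaces}

Call a connected space \emph{almost $p$-finite} if its fundamental group is finite and its universal cover is $p$-finite.

\begin{prop}\label{prop:almost}
If $X$ is almost $p$-finite, then $\rho:\Spc(\D(X))\to V_X$ is a homeomorphism.
\end{prop}

\begin{proof}
Let $f:X'\to X$ be the cover given by a Sylow $p$-subgroup of $\pi_1X$. Then $X'$ and $X''=X'\times_XX'$ are $p$-finite. The transfer shows that $f^*:\D(X)\to\D(X')$ is faithful and that $H^*X$ is the equalizer of $H^*X'\rightrightarrows H^*X''$.

By (L1) and (L3), $T_E^0H^*X$ consists of the functions on $[BE,X']$ that are constant on the fibers of $[BE,X']\to[BE,X]$. Such functions separate the fibers, so Lemma \ref{lem:orbits} applies to $f$. Also $f_*$ is surjective by Theorem \ref{thm:cover}, and hence so is $\rho$.

Let $M\in\D(X)$. By Theorem \ref{thm:pfinite}, we may regard $Z'=\supp(f^*M)$ as a closed constructible subset of $V_{X'}$. Its two preimages in $V_{X''}$ agree. Lemma \ref{lem:orbits} thus gives $Z'=f_*^{-1}(Z)$ for some $Z\subseteq V_X$. The set $Z$ is constructible, because a surjection of compact Hausdorff spaces is a quotient map. It is closed by Theorem \ref{thm:cover}.

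Since $\Spc(f^*)$ is surjective, $\supp(M)=\rho^{-1}(Z)$. So the $T_0$ space $\Spc(\D(X))$ carries the topology induced by the surjection $\rho$, which proves the claim.
\end{proof}

Continuity now yields the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a base point. The pointed maps $X\to X_\alpha$ to almost $p$-finite spaces form a cofiltered system, since the base point component of a finite limit of such spaces is again almost $p$-finite. We have $H^*X=\colim H^*X_\alpha$, because classes and their nullhomotopies are represented by maps to $K(\ZZ/p,n)$ and lifts to the corresponding fibers.

A morphism in $\D(X)$ is classified by a map $X\to B\mathrm{Aut}(u)$, where $u$ is an arrow of perfect $\FF_p$-complexes. This classifying space is almost $p$-finite, so the morphism comes from some $\D(X_\alpha)$. The pullback functors are conservative because the spaces are connected. Continuity and Proposition \ref{prop:almost} give
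\[\Spc(\D(X))\cong\lim\Spc(\D(X_\alpha))\cong\lim V_{X_\alpha}\cong V_X.\]

Finally, $\Perf(C^*X)$ is the thick subcategory of $\D(X)$ generated by $\one$. The first map in the theorem is therefore surjective. Since the composite is a homeomorphism, both maps are.
\end{proof}

For $M\in\D(X)$, let $\ann(M)\subseteq H^*X$ be the ideal of classes that act as zero on $M$.

\begin{cor}
Let $X$ be connected and $M,N\in\D(X)$. Then $M\in\langle N\rangle$ if and only if $\ann(N)\subseteq\sqrt{\ann(M)}$. Moreover, $\langle M\rangle=\langle\one/a\rangle$ for some finite sequence $a$ in $H^*X$.
\end{cor}

\begin{proof}
A class $s$ is nilpotent on $M$ exactly when $\supp(M)\subseteq\supp(\one/s)$. So the closed set $\rho(\supp(M))$ equals $V(\ann(M))$. Its complement is quasi-compact, so it has the form $V(a)$.
\end{proof}

\section{Spaces with Noetherian cohomology}

Now assume that $X$ is connected and $K=H^*X$ is Noetherian, and put $R=C^*X$. We use the functors $\Gamma_\p$ of \cite{bik-strat}. The category $\Gamma_\p\Mod(R)$ consists of the modules whose homotopy is $\p$-local and $\p$-power torsion. If $a$ generates $\p$, this category is generated by $(R/a)_\p$. By \cite[Sections 3 and 4]{bik-strat}, Theorem \ref{thm:strat} follows once each $\Gamma_\p\Mod(R)$ is shown to be a minimal localizing subcategory. For $X=BE$ this is known \cite{bik-groups}.

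Fix $\p$. There are finitely many unstable algebra maps $K\to H^*E$ whose common kernel is nilpotent \cite{rector,bz}. By Theorem \ref{thm:cover}, we can write $\p=\varphi^{-1}(\q)$ for a map $\varphi:K\to H=H^*E$. Choose $E$ of minimal rank. Let $e$ be the product of the nonzero elements of $\beta H^1$. Then $e\notin\q$, since otherwise $\q$ would come from a proper subgroup. Put $S=C^*BE$.

Write $R=\colim C^*X_\alpha$ with $X_\alpha$ connected and $p$-finite. By (L3), $\varphi$ selects a component $Y_\alpha$ of each $\Map(BE,X_\alpha)$. The algebra $R_\varphi=\colim C^*Y_\alpha$ has as its cohomology $T$ the component of $T_EK$ at $\varphi$. Let $\m=T^{>0}$. Evaluation gives a map of $S$-algebras
\[g:R\otimes S\to R_\varphi\otimes S,\]
with tensor products over $\FF_p$. A cofiltered limit of nonempty $p$-finite spaces is nonempty, so we can choose an augmentation of $R_\varphi$. Composing it with $g$ gives a map $R\to S$ that realizes $\varphi$.

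Let $J$ be the kernel of the resulting map $K\otimes H\to H$. Let $\Q\subseteq K\otimes H$ and $\Q'\subseteq T\otimes H$ be the preimages of $\q$.

\begin{lem}\label{lem:smith}
The ring $T$ is Noetherian, and $(K\otimes H)_\Q\to(T\otimes H)_{\Q'}$ induces an isomorphism on completions.
\end{lem}

\begin{proof}
Let $\Fix$ be the left adjoint of the functor $H\otimes-$ from unstable modules to unstable $H$-modules. It is exact, carries $\otimes_H$ to $\otimes$, and satisfies $\Fix(K\otimes H)=T_EK$ \cite{lannes}. The algebraic localization theorem \cite{dw,lz} says that if $N$ is finitely generated over $H$, then $N\to H\otimes\Fix(N)$ becomes an isomorphism after inverting $e$.

Now $\Fix(J)$ is the kernel of the character $T_EK\to\FF_p$ given by $\varphi$, and $\Fix(J^n)=\Fix(J)^n$. Hence $\Fix((K\otimes H)/J^n)=T/\m^n$. Since $(K\otimes H)/J^n$ is finitely generated over $H$, the map $g$ induces
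\[((K\otimes H)/J^n)[e^{-1}]\cong(T/\m^n\otimes H)[e^{-1}]\]
for all $n$. Taking $n=2$ shows that $\m/\m^2$ is finite-dimensional, so the connected graded algebra $T$ is finitely generated. The second assertion follows because $e\notin\q$.
\end{proof}

\begin{lem}\label{lem:graph}
As an $R\otimes S$-module, $\Gamma_\Q(R\otimes S)$ lies in $\Loc(\Gamma_\q S)$.
\end{lem}

\begin{proof}
Local cohomology depends only on the completion. So Lemma \ref{lem:smith} and the local cohomology spectral sequence show that $g$ induces an equivalence
\[\Gamma_\Q(R\otimes S)\simeq\Gamma_{\Q'}(R_\varphi\otimes S)=\Gamma_\m R_\varphi\otimes\Gamma_\q S.\]
The module $\Gamma_\m R_\varphi$ is built from the Koszul object on generators of $\m$, whose total homotopy is finite-dimensional. Over a coconnective algebra with $H^0=\FF_p$, any such module lies in the thick subcategory generated by $\FF_p$ \cite[Section 3]{dgi}. Thus the right side lies in $\Loc(\FF_p\otimes\Gamma_\q S)$. Restricting along $g$ gives the result.
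\end{proof}

\begin{lem}\label{lem:koszul}
If $a$ generates $\p$, then the $R$-module $(R/a)_\p$ lies in $\Loc(\Gamma_\q S)$.
\end{lem}

\begin{proof}
The local map $K_\p\to(K\otimes H)_\Q$ is flat. Its closed fiber is a regular local ring, tensored with an exterior algebra if $p$ is odd. Lift a regular system of parameters of that regular ring to a sequence $t$ in $\Q$, and put $P=(R\otimes S)_\Q/t$. By the local criterion for flatness, $t$ is a regular sequence and $\pi_*P$ is faithfully flat over $K_\p$.

Lifting a basis of $\pi_*P/\p$ gives a map to $P$ from a nonzero free $R_\p$-module. On homotopy it is an isomorphism modulo every power of $\p$. A power of $\p$ kills $\pi_*(R/a)$, so by flatness the map becomes an equivalence after tensoring with $R/a$. Hence $(R/a)_\p$ is, up to a shift, a retract of $P/a$. But $P/a$ belongs to $\Gamma_\Q\Mod(R\otimes S)$, and Lemma \ref{lem:graph} applies.
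\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strat}]
Let $M$ be a nonzero object of $\Gamma_\p\Mod(R)$. Then $M/a\neq0$, so $M\otimes_R\Gamma_\q S\neq0$ by Lemma \ref{lem:koszul}. By minimality for $BE$, this $S$-module builds $\Gamma_\q S$. As an $R$-module it lies in $\Loc(M)$. Therefore $\Gamma_\q S\in\Loc(M)$, and Lemma \ref{lem:koszul} gives $(R/a)_\p\in\Loc(M)$. Thus $\Loc(M)=\Gamma_\p\Mod(R)$.
\end{proof}

\begin{cor}
If $X$ is connected and $H^*X$ is Noetherian, then every smashing localization of $\Mod(C^*X)$ is finite.
\end{cor}

\begin{proof}
This follows from Theorem \ref{thm:strat} by \cite[Theorem 6.3]{bik-strat}.
\end{proof}

\appendix

\section{Prime ideals of unstable algebras}

Let $K$ be any unstable algebra. For an unstable $K$-module $M$, define
\[M^\flat=\colim\bigl(M^\ev\xrightarrow{P_0}M^\ev\xrightarrow{P_0}\cdots\bigr).\]
Then $K^\flat$ is the perfection of $K^\ev$. The Cartan formula gives $P_0(am)=a^pP_0(m)$, so $M\mapsto M^\flat$ is an exact functor to $K^\flat$-modules. We forget the gradings on $K^\flat$ and $M^\flat$.

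\begin{lem}\label{lem:embed}
For every unstable $K$-module $M$, there are an unstable $K$-algebra $\Pi=\prod H^*E_\alpha$ and a map of unstable $K$-modules $M\to\Pi$ such that $M^\flat\to\Pi^\flat$ is injective. In particular, an element of $K$ killed by all unstable algebra maps $K\to H^*E$ is nilpotent.
\end{lem}

\begin{proof}
Let $N$ be the common kernel of all unstable module maps $M\to H^*E$. Since each $H^*E$ is injective, $N$ has no nonzero map to any $H^*E$. So $N^\flat=0$ by (L2).

If $m\notin N$, then for some $E$ its image in $H^*E\otimes T_E^0M$ is nonzero. All local rings of $T_E^0K$ equal $\FF_p$. So this image survives under a functional $T_E^0M\to\FF_p$ that is linear over some character of $T_E^0K$. The resulting map $M\to H^*E$ is $K$-linear for the corresponding map $K\to H^*E$, and it does not kill $m$. Take the product of these maps.

When $M=K$, each of the maps is a scalar multiple of an algebra map. This gives the last assertion.
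\end{proof}

We recall two facts from \cite[Lemma 3.16]{bs} and its proof. First, perfect algebras over a perfect ring are Tor-independent. Second, an ideal of the form $(g^{1/p^\infty})$ in a perfect ring is flat.

\begin{lem}\label{lem:tor}
Let $M$ be an unstable $K$-module and $B$ a perfect $K^\flat$-algebra.
\begin{enumerate}[(i)]
\item $\Tor_i^{K^\flat}(M^\flat,B)=0$ for $i>0$.
\item If $a\in B$ and $z\in M^\flat\otimes_{K^\flat}B$ satisfy $a^2z=0$, then $az=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), by passing to filtered colimits we may assume that $B$ is the perfection of $K^\flat[x_1,\dots,x_n]/(g_1,\dots,g_r)$. Then $B$ has flat dimension at most $r$. Lemma \ref{lem:embed} gives an exact sequence
\[0\to M^\flat\to\Pi^\flat\to M_1^\flat\to0,\]
where $M_1$ is again an unstable $K$-module and $\Pi^\flat$ is a perfect algebra. Hence $\Tor_i(M^\flat,B)\cong\Tor_{i+1}(M_1^\flat,B)$ for $i>0$. Repeating this $r$ times proves (i).

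By (i) for $M_1$, the module $M^\flat\otimes B$ embeds in $\Pi^\flat\otimes B$. This ring is perfect, hence reduced, which proves (ii).
\end{proof}

The reduction to valuation rings of rank one in the next proof is borrowed from the theory of the arc topology \cite{bm}.

\begin{thm}\label{thm:cover}
Let $K\to K'$ be a map of unstable algebras whose kernel consists of nilpotent elements. Then $\Spec^h(K')\to\Spec^h(K)$ is surjective. Moreover, a constructible subset of $\Spec^h(K)$ is closed whenever its preimage is closed.
\end{thm}

\begin{proof}
Passing to the largest homogeneous subideal is a natural spectral retraction $\Spec(K^\flat)=\Spec(K^\ev)\to\Spec^h(K)$. It therefore suffices to prove both assertions for $\Spec(K'^\flat)\to\Spec(K^\flat)$.

Let $M$ be the cokernel of $K\to K'$. For a perfect $K^\flat$-algebra $B$, put $B'=K'^\flat\otimes_{K^\flat}B$. By Lemma \ref{lem:tor}(i), the sequence
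\[0\to B\to B'\to M^\flat\otimes_{K^\flat}B\to0\]
is exact. Taking $B$ to be a residue field proves surjectivity.

Now let $Z$ be constructible with closed preimage, and suppose that $Z$ is not closed. Then $Z$ is not stable under specialization. So there is a perfect valuation ring $B$ over $K^\flat$ whose generic point maps into $Z$ and whose closed point does not. Membership in $Z$ depends on the vanishing of finitely many elements. Hence, for some nonzero nonunit $a\in B$, the largest prime not containing $a$ maps into $Z$, while the smallest prime containing $a$ does not. Dividing by the first prime and localizing at the second, we may assume that $B$ has rank one.

The preimage of $Z$ in $\Spec(B')$ is then the locus $a\neq0$, which is therefore closed as well as open. As $B'$ is reduced, there is $c\in B'$ such that $\epsilon=ac$ is idempotent and $a\epsilon=a$. Then $a^2c=a$ lies in $B$. Lemma \ref{lem:tor}(ii), applied to the class of $c$, gives $\epsilon\in B$. Thus $\epsilon$ is $0$ or $1$.

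If $\epsilon=0$, then $a=0$, which is false. If $\epsilon=1$, then $\Spec(B')$ misses the closed point of $\Spec(B)$, contrary to surjectivity. Hence $Z$ is closed.
\end{proof}

\begin{thebibliography}{BCHV22}

\bibitem[AS82]{avrunin-scott} G. Avrunin and L. Scott, \emph{Quillen stratification for modules}, Invent. Math. 66 (1982).

\bibitem[Bal05]{balmer-spec} P. Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. 588 (2005).

\bibitem[Bal10]{balmer-sss} P. Balmer, \emph{Spectra, spectra, spectra}, Algebr. Geom. Topol. 10 (2010).

\bibitem[Bal18]{balmer-surj} P. Balmer, \emph{On the surjectivity of the map of spectra associated to a tensor-triangulated functor}, Bull. Lond. Math. Soc. 50 (2018).

\bibitem[BCHV19]{bchv-groups} T. Barthel, N. Castellana, D. Heard, and G. Valenzuela, \emph{Stratification and duality for homotopical groups}, Adv. Math. 354 (2019).

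\bibitem[BCHV22]{bchv} T. Barthel, N. Castellana, D. Heard, and G. Valenzuela, \emph{On stratification for spaces with Noetherian mod $p$ cohomology}, Amer. J. Math. 144 (2022).

\bibitem[BCR97]{bcr} D. Benson, J. Carlson, and J. Rickard, \emph{Thick subcategories of the stable module category}, Fund. Math. 153 (1997).

\bibitem[BG14]{bg} D. Benson and J. Greenlees, \emph{Stratifying the derived category of cochains on $BG$ for $G$ a compact Lie group}, J. Pure Appl. Algebra 218 (2014).

\bibitem[BIK11a]{bik-groups} D. Benson, S. Iyengar, and H. Krause, \emph{Stratifying modular representations of finite groups}, Ann. of Math. 174 (2011).

\bibitem[BIK11b]{bik-strat} D. Benson, S. Iyengar, and H. Krause, \emph{Stratifying triangulated categories}, J. Topol. 4 (2011).

\bibitem[BM21]{bm} B. Bhatt and A. Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).

\bibitem[BS17]{bs} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

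\bibitem[BZ88]{bz} C. Broto and S. Zarati, \emph{Nil-localization of unstable algebras over the Steenrod algebra}, Math. Z. 199 (1988).

\bibitem[Car55]{cartan} H. Cartan, \emph{Alg\`ebres d'Eilenberg--Mac Lane et homotopie}, S\'eminaire Henri Cartan 7 (1954--55).

\bibitem[Dwy74]{dwyer} W. Dwyer, \emph{Strong convergence of the Eilenberg--Moore spectral sequence}, Topology 13 (1974).

\bibitem[DGI06]{dgi} W. Dwyer, J. Greenlees, and S. Iyengar, \emph{Duality in algebra and topology}, Adv. Math. 200 (2006).

\bibitem[DW91]{dw} W. Dwyer and C. Wilkerson, \emph{Smith theory and the functor $T$}, Comment. Math. Helv. 66 (1991).

\bibitem[Gal18]{gal-filtered} M. Gallauer, \emph{Tensor triangular geometry of filtered modules}, Algebra Number Theory 12 (2018).

\bibitem[Gal19]{gal-tate} M. Gallauer, \emph{tt-geometry of Tate motives over algebraically closed fields}, Compos. Math. 155 (2019).

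\bibitem[HS98]{hs} M. Hopkins and J. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem[Kol88]{kollar} J. Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Lan92]{lannes} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992).

\bibitem[LZ95]{lz} J. Lannes and S. Zarati, \emph{Th\'eorie de Smith alg\'ebrique et classification des $H^*V$-$\mathcal U$-injectifs}, Bull. Soc. Math. France 123 (1995).

\bibitem[Lit24]{litterell} C. Litterell, \emph{Tensor triangular geometry of modules over the mod 2 Steenrod algebra}, arXiv preprint (2024).

\bibitem[Mat17]{mathew} A. Mathew, \emph{Residue fields for a class of rational $E_\infty$-rings and applications}, J. Pure Appl. Algebra 221 (2017).

\bibitem[Nee92]{neeman} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

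\bibitem[Pal01]{palmieri} J. Palmieri, \emph{Stable homotopy over the Steenrod algebra}, Mem. Amer. Math. Soc. 151 (2001).

\bibitem[QV72]{qv} D. Quillen and B. Venkov, \emph{Cohomology of finite groups and elementary abelian subgroups}, Topology 11 (1972).

\bibitem[Rec84]{rector} D. Rector, \emph{Noetherian cohomology rings and finite loop spaces with torsion}, J. Pure Appl. Algebra 32 (1984).

\bibitem[Sch94]{schwartz} L. Schwartz, \emph{Unstable modules over the Steenrod algebra and Sullivan's fixed point set conjecture}, University of Chicago Press, 1994.

\bibitem[Sha12]{shamir} S. Shamir, \emph{Stratifying derived categories of cochains on certain spaces}, Math. Z. 272 (2012).

\bibitem[Tho97]{thomason} R. Thomason, \emph{The classification of triangulated subcategories}, Compos. Math. 105 (1997).

\end{thebibliography}

\end{document}
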